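\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\C{{\mathbb C}}
\def\F{{\mathbb F}}
\def\T{{\mathbb T}}
\def\bS{{\mathbb S}}
\def\cG{{\mathcal G}}
\def\x{{\mathsf x}}
\def\y{{\mathsf y}}
\def\ra{\rightarrow}
\def\Hom{\operatorname{Hom}}

\begin{document}

\title{Ceresa cycles of Fermat quotients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Ceresa cycle of a hyperelliptic curve is algebraically trivial. We prove that the Ceresa cycle of every non-hyperelliptic Fermat quotient $y^N=x^a(1-x)^b$ of prime degree $N$ has infinite order modulo algebraic equivalence. We prove the same, with finitely many exceptions, in arbitrary degree, and more generally for all abelian covers of the line branched at three points.
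\end{abstract}

\maketitle

\section{Introduction}

A smooth projective complex curve $C$, mapped to its Jacobian, gives a homologically trivial cycle $C-[-1]_*C$. Its class $\kappa(C)$ modulo algebraic equivalence does not depend on the base point and will be called the {\it Ceresa class}. It vanishes when $C$ is hyperelliptic and has infinite order when $C$ is very general of genus at least $3$ \cite{Ce}. For an individual curve it is usually hard to decide whether $\kappa(C)$ is torsion.

The oldest test cases are the Fermat curves and their quotients
\begin{equation}\label{quotient}
y^N=x^a(1-x)^b.
\end{equation}
Harris \cite{Ha} proved that $\kappa\neq 0$ for the Fermat quartic, and Bloch \cite{Bl} proved that this class has infinite order. Kimura \cite{Ki} did the same for the Klein quartic, which has $N=7$. Otsubo \cite{Ot} and Tadokoro \cite{Ta} checked numerically that $\kappa\neq 0$ in many further cases. Their criteria for infinite order require the irrationality of certain hypergeometric values. Modulo rational equivalence, infinite order was proved by Eskandari and Murty \cite{EM1} for Fermat curves of prime degree $>7$, and by Nemoto \cite{Ne} for certain special quotients. Modulo algebraic equivalence, the two quartics are the only examples of infinite order recorded in \cite{Ne}. For results on other curves, obtained from semistable reduction, see \cite{SS}.

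Eskandari and Murty \cite{EM2} raised the problem of treating the quotients (\ref{quotient}) of prime degree; cf.\ also \cite[\S 3.3]{LS}. In composite degree there are non-hyperelliptic curves with torsion Ceresa class: $y^9=x(1-x)^2$, by Beauville and Schoen \cite{BS}, and $y^{12}=x(1-x)^3$, by Lilienfeldt and Shnidman \cite{LS}. The computer search in \cite{LS} found very few candidates for further examples, but it cannot exclude any curve.

Our aim is to determine which of these curves have torsion Ceresa class. In prime degree we obtain a complete answer:

\begin{theorem}\label{main1}
If $N\geq 5$ is prime and $N\nmid ab(a+b)$, then the Ceresa class of the curve (\ref{quotient}) is torsion if and only if the curve is hyperelliptic.
\end{theorem}

In general we obtain the answer up to a finite set:

\begin{theorem}\label{main2}
Among the non-hyperelliptic curves of genus $\geq 3$ that are abelian covers of ${\mathbb P}^1$ branched at three points, only finitely many, up to isomorphism, have torsion Ceresa class. In particular this holds for the curves (\ref{quotient}) as $N,a,b$ all vary.
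\end{theorem}

More explicit versions are Theorems \ref{prime} and \ref{finite} below. Our proof of Theorem \ref{main2} ends with a compactness argument and does not list the exceptions. We use non-archimedean Abel--Jacobi maps throughout, and make no claim about the complex one, which is the one studied in \cite{EM1,EM2}.

Both proofs pass through the fundamental group, by a theorem of Hain and Matsumoto \cite{HM}. As in \cite{Ha,Bl}, algebraic equivalence is controlled by the part of the cohomology of type $(3,0)$. For Theorem \ref{main2} we take a Frobenius lift $\phi$ at a prime $p$ of good reduction, and two holomorphic forms $\omega_i$ such that $\phi^*\omega_i/p$ is holomorphic up to an exact form. From these we build a $1$-form which, for our curves, has a $p$-integral primitive if $\kappa$ is torsion. Its leading term at a cusp shows that no such primitive exists. This $1$-form can be viewed as an arithmetic counterpart of the adjoint form of Collino and Pirola \cite{CP}, and it is close to the expression found by Darmon and Rotger \cite{DR} for diagonal cycles on modular curves. For Theorem \ref{main1} we work at the prime $N$ and use Ihara's Galois Lie algebra \cite{Ih1,Ih2} in degrees $3$ and $5$.

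Here is the plan of the paper. Section 2 describes the curves. Section 3 relates the Ceresa class to the fundamental group. Sections 4 and 5 collect what we need about Frobenius lifts and Soul\'e characters. Section 6 states the results in detail, and Section 7 proves them.

\section{Geometric setting}

This section fixes notation for abelian covers and their differentials.

Consider the compact group
$$\T=\{\lambda=(\alpha,\beta,\gamma)\in({\mathbb R}/\Z)^3;\ \alpha+\beta+\gamma=0\}.$$
Coordinates will be represented by real numbers in $[0,1)$. Let $\Phi\subset\T$ be the open triangle where $\alpha,\beta,\gamma>0$ and $\alpha+\beta+\gamma=1$. If no coordinate of $\lambda$ is zero, then exactly one of $\pm\lambda$ lies in $\Phi$.

For a finite subgroup $\Lambda\subset\T$, let $C_\Lambda$ be the smooth projective curve whose function field is generated over $\C(x)$ by the functions $x^\alpha(1-x)^\beta$, $\lambda\in\Lambda$. By Kummer theory these are all the connected abelian covers of ${\mathbb P}^1$ unramified outside $0,1,\infty$. The character group of the covering group is $\Lambda$. The curve (\ref{quotient}) corresponds to the group generated by $(a,b,-a-b)/N$. A permutation of the three coordinates replaces $C_\Lambda$ by an isomorphic curve.

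The points above $0,1,\infty$ are the {\it cusps}; let $U$ be their complement. For $0\neq\lambda\in\Lambda$ the $\lambda$-eigenspace of $H^1(U)$ has dimension $1$. It contains a non-zero holomorphic form on $C_\Lambda$ exactly when $\lambda\in\Phi$, namely
$$\omega_\lambda=x^\alpha(1-x)^{\beta-1}\frac{dx}{x}.$$
So the genus of $C_\Lambda$ is $|\Lambda\cap\Phi|$.

We call {\it exceptional} the six subgroups of $\T$ obtained from $\{\alpha=\beta\}$ and $\{2\alpha=0\}$ by permuting coordinates. If $\Lambda$ lies in one of them, then $C_\Lambda$ is a quotient of a curve $y^n=x(1-x)$ or $u^2+v^n=1$. It then has a function of degree at most $2$, and $\kappa(C_\Lambda)=0$.

Finally, a finite map $f:C\ra C'$ satisfies $f_*\kappa(C)=\deg(f)\,\kappa(C')$. Hence, if $\kappa(C_\Lambda)$ is torsion, so is $\kappa(C_{\Lambda'})$ for every subgroup $\Lambda'\subset\Lambda$.

\section{Ceresa class and fundamental group}

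Here we translate the torsion of $\kappa$ into a statement about Galois representations.

Let $p$ be a prime, and let $K\subset\C$ be a finite extension of $\Q$ or of $\Q_p$, with absolute Galois group $G_K$. Let $C/K$ be a curve of genus $g\geq3$ with Jacobian $J$, and let $o\in C(K)$. Let $\Pi$ be the pro-$p$ fundamental group of $(C_{\overline K},o)$ and $I\subset\Z_p[[\Pi]]$ the augmentation ideal. Put
$$H=\Hom(I/I^2,\Q_p),\quad E=\Hom(I/I^3,\Q_p),\quad R=\Hom(I^2/I^3,\Q_p).$$
Then $H=H^1(C_{\overline K},\Q_p)$, and $R\subset H\otimes H$ is the kernel of the cup product. The sequence
\begin{equation}\label{ext}
0\ra H\ra E\ra R\ra 0
\end{equation}
has a class $[E]\in H^1(G_K,\Hom(R,H))$. We use \cite[Theorem 3]{HM} in the following form.

\begin{theorem}[Hain--Matsumoto]\label{HMthm}
The class $[E]$ is the image of the $p$-adic Abel--Jacobi class of $C-[-1]_*C$ under a $G_K$-equivariant linear map
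$$H^{2g-3}(J_{\overline K},\Q_p(g-1))\ra\Hom(R,H).$$
\end{theorem}

\begin{lemma}\label{level}
Assume $\kappa(C)$ is torsion. Then there is a $G_K$-stable subspace $M\subset\Hom(R,H)$ such that:

1) the image of $[E]$ in $H^1(G_K,\Hom(R,H)/M)$ is zero;

2) over a finite extension of $K$, $M$ is a quotient of the rational Tate module of an abelian variety.
\end{lemma}

{\it Proof}. Algebraic equivalence over $\C$ and over $\overline K$ agree. So, over a finite Galois extension $K'/K$, a non-zero multiple of $C-[-1]_*C$ is rationally equivalent to the image, under a correspondence, of a divisor of degree $0$ on a smooth projective curve $C'$. Abel--Jacobi maps commute with correspondences. By Theorem \ref{HMthm}, the restriction of $[E]$ to $G_{K'}$ therefore comes from $H^1(G_{K'},V_p\operatorname{Jac}C')$, through a $G_{K'}$-equivariant map $V_p\operatorname{Jac}C'\ra\Hom(R,H)$. Let $M$ be the sum of the $G_K$-translates of the image of this map. Then 2) holds. So does 1), because restriction to $G_{K'}$ is injective on cohomology with coefficients in a $\Q_p$-vector space. \qed

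\section{Review of the $p$-adic setting}\label{padic}

We recall how Frobenius acts on the de Rham version of (\ref{ext}), and prove an integrality lemma.

Let $p$ be odd, let $W$ be the ring of Witt vectors of a finite field of characteristic $p$, with Frobenius $\sigma$, and let $K=W[1/p]$. Let ${\mathcal C}/W$ be a smooth projective curve of genus $\geq3$ with geometrically connected fibers. Put $C={\mathcal C}_K$ and $V=H^0({\mathcal C},\Omega^1)$. Let ${\mathcal U}$ be the complement of a non-empty finite set $S$ of disjoint sections, and let $A$ be the weak completion of ${\mathcal O}({\mathcal U})$. We fix a $\sigma$-linear Frobenius lift $\phi$ on $A$, and a point $o\in{\mathcal U}(W)$ with $\phi(f)(o)=\sigma(f(o))$ for all $f\in A$.

Let ${\mathcal B}$ be the $K$-vector space of iterated integrals of length $1$ and $2$ along loops at $o$. It is generated by symbols $[\eta]$ and $[\eta_1|\eta_2]$, linear in each $\eta,\eta_i\in\Omega^1_A[1/p]$, with the relations
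\begin{equation}\label{bar}
[df]=0,\qquad [df|\eta]=[f\eta],\qquad [\eta|df]=-[f\eta]\qquad\text{for } f(o)=0.
\end{equation}
Frobenius acts on ${\mathcal B}$ by applying $\phi^*$ to each entry. The comparison theorem for unipotent fundamental groups \cite{Ol}, together with the standard description of their de Rham realization \cite{KH,Kim}, gives the following.

\medskip

1) The representation $E$ is crystalline. Write $D=D_{\rm cris}$. The inclusion ${\mathcal U}_K\subset C$ induces a Frobenius-equivariant injection $D(E)\subset{\mathcal B}$, which on $D(H)=H^1_{\rm dR}(C)$ is restriction of cohomology classes.

2) For $\omega_1,\omega_2\in V[1/p]$, the symbol $[\omega_1|\omega_2]$ lies in ${\rm Fil}^2D(E)$ and maps to $\omega_1\otimes\omega_2\in D(R)$.

\medskip

For $P\in S$ choose a local parameter $z$ along $P$, and let $B_P$ be the $p$-adic completion of $W((z))$. Expansion at $P$ embeds $A$ in $B_P$. The lift $\phi$ extends to $B_P$ as a substitution
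\begin{equation}\label{Delta}
f(z)\mapsto f^\sigma(z^p+p\Delta),\qquad \Delta\in B_P.
\end{equation}
Indeed, $z$ is an \'etale coordinate on an open set meeting the special fiber, and there a Frobenius lift is determined by its value on $z$.

\begin{lemma}\label{integral}
Let $f\in A[1/p]$ satisfy $df\in dB_P+W[[z]][1/p]\,dz$ for every $P\in S$. Then $f-f(o)\in A$.
\end{lemma}

{\it Proof}. We may assume $f(o)=0$. By hypothesis, at each $P$ the negative powers of $z$ in $f$ have coefficients in $W$. Let $n\geq0$ be minimal with $p^nf\in A$. If $n>0$, the reduction of $p^nf$ has no pole on the special fiber of ${\mathcal C}$ and vanishes at $o$. So it is zero, which contradicts the minimality of $n$. \qed

\section{Soul\'e characters}\label{soule}

This section produces the Galois element used in prime degree.

Let $\ell\geq7$ be a prime. Let $F$ be the pro-$\ell$ fundamental group of ${\mathbb P}^1_{\overline\Q}\setminus\{0,1,\infty\}$ at the standard tangential base point at $0$. It is free on inertia generators $\xi_0,\xi_1$, and $\xi_\infty=(\xi_0\xi_1)^{-1}$ is an inertia generator at $\infty$. Let $F^m$ be the lower central series. The associated graded Lie algebra is free over $\Z_\ell$ on the classes $X,Y$ of $\xi_0,\xi_1$. Write $\x=\operatorname{ad}X$ and $\y=\operatorname{ad}Y$, and put
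$$\psi_3=(\x+\y)[X,Y],\qquad
\psi_5=(2\x^3+2\y^3+3\y\x^2+3\x\y^2+\x^2\y+\y^2\x)[X,Y].$$
For $m=3,5$ let $D_m$ be the derivation with $D_mX=0$ and $D_mY=[Y,\psi_m]$.

An element $\tau$ of $\cG={\rm Gal}(\overline\Q/\Q(\mu_{\ell^\infty}))$ acts on $F$ by
$$\xi_0\mapsto\xi_0,\qquad \xi_1\mapsto f_\tau^{-1}\xi_1f_\tau,\qquad f_\tau\in F^2.$$
Let $\cG^m$ be the subgroup where $f_\tau\in F^m$. For $\tau\in\cG^m$ let $\psi_\tau$ be the class of $f_\tau$ in $F^m/F^{m+1}$. The following facts are known.

\medskip

1) The map $\tau\mapsto\psi_\tau$ embeds $\cG^m/\cG^{m+1}$ in the degree $m$ part of Ihara's stable derivation algebra, tensored with $\Q_\ell$. That part is zero for $m=2,4$, and is spanned by $\psi_m$ for $m=3,5$. Conjugation by $G_\Q$ acts on $\cG^m/\cG^{m+1}$ by the $m$-th power of the cyclotomic character \cite{Ih1,Ih2}.

2) For odd $m\geq3$, the Soul\'e character is a $G_\Q$-equivariant homomorphism $\chi_m:\cG\ra\Z_\ell(m)$. On $\cG^m$ it equals $\pm(\ell^{m-1}-1)(m-1)!$ times the coefficient of $X^{m-1}Y$ in $\psi_\tau$ \cite{Ih1,Ih2}; cf.\ \cite[\S2]{Sh}.

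3) For odd $m$ with $3\leq m\leq\ell-2$, the character $\chi_m$ is surjective if the $\ell$-class group of $\Q(\mu_\ell)$ has trivial eigenspace for the $(\ell-m)$-th power of the Teichm\"uller character \cite{IS,MW}.

4) This eigenspace is trivial for all $\ell\geq7$ when $m=3$ \cite{Ku} and when $m=5$ \cite[\S7]{DEKM}. These results come from the computation of $K_4(\Z)$ and $K_8(\Z)$.

\begin{lemma}\label{commutator}
There is a commutator $\tau$ of two elements of $\cG$ such that $\xi_1^{-1}\tau(\xi_1)$ lies in $F^9$, and its class modulo $F^{10}$ is a unit multiple of $[D_3,D_5](Y)$.
\end{lemma}

{\it Proof}. By 3) and 4), $\chi_3$ and $\chi_5$ are surjective. By 1) and 2), $\cG=\cG^3$ and $\cG/\cG^5\simeq\Z_\ell(3)$. Since $\F_\ell(3)\not\simeq\F_\ell(5)$, the character $\chi_5$ remains surjective on $\cG^5$. By 1) and 2) again, for $m=3,5$ there is $\tau_m\in\cG^m$ with $\psi_{\tau_m}$ a unit multiple of $\psi_m$. Thus $\tau_m$ induces a unit multiple of $D_m$ on the graded Lie algebra. The commutator of two such automorphisms induces the bracket of their derivations, so $\tau=[\tau_3,\tau_5]$ has the required property. \qed

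\section{Statement of the main results}

Our first result applies to any curve as in Section \ref{padic}.

\begin{theorem}\label{criterion}
Let $\omega_1,\omega_2\in V$ and assume
$$\frac{\phi^*}{p}\,\omega_i=\omega_i'+dg_i,\qquad \omega'_i\in V[1/p],\quad g_i\in A[1/p].$$
Then the following hold:

1) $\omega_i'\in V$ and $g_i-g_i(o)\in A$.

2) Suppose $g_1,g_2\in A$. If $\kappa(C)$ is torsion, then the form
$$T=g_1\omega_2'-g_2\omega_1'+g_1\,dg_2$$
belongs to $V+dA$.
\end{theorem}

The strength of 2) is that the primitive lies in $A$ and not merely in $A[1/p]$. This allows the conclusion to be refuted modulo $p$. For the curves $C_\Lambda$ the refutation is combinatorial.

\begin{definition}
Let $p$ be an odd prime. A pair $\lambda_1,\lambda_2\in\T$, with first coordinates $\alpha_1,\alpha_2$, is {\it $p$-admissible} if
$$\lambda_1,\ \lambda_2,\ p\lambda_1,\ p\lambda_2,\ -p(\lambda_1+\lambda_2)\in\Phi
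\qquad\text{and}\qquad
\lfloor p\alpha_1\rfloor+\lfloor p\alpha_2\rfloor=p.$$
\end{definition}

Since $p\lambda_i\in\Phi$ forces $p\alpha_i\notin\Z$, these pairs form an open subset of $\T^2$.

\begin{theorem}\label{admissible}
Assume $C_\Lambda$ has genus $\geq3$ and $\Lambda$ contains a $p$-admissible pair for some odd prime $p\nmid|\Lambda|$. Then $\kappa(C_\Lambda)$ has infinite order.
\end{theorem}

\begin{remark}
The pair $\lambda_1=(24,1,2)/27$, $\lambda_2=7\lambda_1$ is $5$-admissible. So the Ceresa class of $y^{27}=x(1-x)^2$ has infinite order, whereas that of its quotient $y^9=x(1-x)^2$ is torsion \cite{BS}.
\end{remark}

The next two statements imply Theorems \ref{main2} and \ref{main1}, respectively, in view of Section 2.

\begin{theorem}\label{finite}
There are only finitely many finite subgroups $\Lambda\subset\T$ which lie in no exceptional subgroup and for which $\kappa(C_\Lambda)$ is torsion.
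\end{theorem}

\begin{theorem}\label{prime}
Let $\ell\geq7$ be a prime. Let $a,b,c$ be integers that are non-zero and pairwise distinct modulo $\ell$, with $a+b+c\equiv0$ mod $\ell$. Then the Ceresa class of $y^\ell=x^a(1-x)^b$ has infinite order.
\end{theorem}

Note that no such triple $a,b,c$ exists modulo $5$.

\section{Proof of the main results}

We begin with the results that use Frobenius lifts.

\medskip

{\it Proof of Theorem \ref{criterion}}. Fix $P\in S$. We compare $\phi$ with the lift $z\mapsto z^p$ by Taylor's formula. Write $\omega_i=f_i(z)dz$ and
$$f_i^\sigma(z^p+w)=\sum_{k\geq0}f_{i,k}w^k,\qquad f_{i,k}\in W[[z]].$$
With $\Delta$ as in (\ref{Delta}), put
\begin{align*}
\epsilon_i&=\sum_{k\geq0}\frac{p^k}{k+1}f_{i,k}\Delta^{k+1},\\
q&=\sum_{k,l\geq0}\frac{p^{k+l}}{(k+1)(k+l+2)}f_{1,k}f_{2,l}\Delta^{k+l+2}.
\end{align*}
Since $p$ is odd, $v_p(jn)\leq n-2$ whenever $1\leq j<n$. So the numerical coefficients are $p$-integral. They also tend to $0$, whence $\epsilon_i,q\in B_P$. Now $p\epsilon_i$ is the integral of $\omega_i^\sigma$ from $z^p$ to $\phi(z)$, and $p^2q$ is the iterated integral of $\omega_1^\sigma\omega_2^\sigma$ between the same limits. Differentiating with respect to both limits gives
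\begin{equation}\label{taylor}
d\epsilon_i=\frac{\phi^*}{p}\omega_i-\eta_i,\qquad
dq=\epsilon_1(\eta_2+d\epsilon_2)-\epsilon_2\eta_1,
\end{equation}
where $\eta_i=f_i^\sigma(z^p)z^{p-1}dz\in W[[z]]dz$.

In particular $dg_i=d\epsilon_i+\eta_i-\omega_i'$ at every $P\in S$. By Lemma \ref{integral}, $g_i-g_i(o)\in A$. Then $\omega_i'$ lies in $\Omega^1_A\cap V[1/p]=V$. This proves 1).

For 2) we may assume $g_i(o)=0$, since adding constants in $W$ to the $g_i$ changes $T$ by an element of $V+dA$. The relations (\ref{bar}) give
\begin{equation}\label{frob}
p^{-2}\phi[\omega_1|\omega_2]=[\omega_1'|\omega_2']+[T].
\end{equation}
Let $M$ be as in Lemma \ref{level}. The preimage of $\Q_p\cdot{\rm id}_R$ in $\Hom(R,E)$ is an extension of $\Q_p$ by $\Hom(R,H)$ with class $[E]$. By the lemma it contains a subrepresentation $\widetilde M$ that is an extension of $\Q_p$ by $M$. Both $M$ and $\widetilde M$ are crystalline, and $D$ is exact and strict for filtrations. So we can choose $s\in{\rm Fil}^0D(\widetilde M)$ above $1$.

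This $s$ is a section $D(R)\ra D(E)$ preserving the filtrations. As ${\rm Fil}^2D(H)=0$, we have $s(\omega\otimes\omega')=[\omega|\omega']$ for all holomorphic $\omega,\omega'$. The map $n=\phi s\phi^{-1}-s$ lies in $D(M)$, and (\ref{frob}) says that
$$[T]=n(\omega_1'\otimes\omega_2').$$
By assertion 2) of Lemma \ref{level} we have $D(M)={\rm Fil}^{-1}D(M)$. So $n$ maps ${\rm Fil}^2D(R)$ into ${\rm Fil}^1D(H)$. Therefore
$$T=\omega+dh,\qquad \omega\in V[1/p],\quad h\in A[1/p],\quad h(o)=0.$$

It remains to remove the denominators. At $P\in S$ the element $r_i=g_i-\epsilon_i\in B_P$ satisfies $dr_i=\eta_i-\omega_i'$, so $r_i\in W[[z]]$. Using (\ref{taylor}) we get
\begin{align*}
T&=(r_1+\epsilon_1)(\eta_2+d\epsilon_2)-r_2\omega_1'-\epsilon_2(\eta_1-dr_1)\\
&=r_1\eta_2-r_2\omega_1'+d(r_1\epsilon_2+q).
\end{align*}
Hence Lemma \ref{integral} applies to $h$ and gives $h\in A$. Then $\omega=T-dh\in V$. \qed

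\medskip

{\it Proof of Theorem \ref{admissible}}. Since $p\nmid|\Lambda|$, the curve $C_\Lambda$ has a smooth model over $W$ on which the cusps are disjoint sections, provided the residue field is large enough. We also assume that the covering group acts over $W$. Let $S$ be the set of cusps. The lift $x\mapsto x^p$ extends to $A$ by
$$\phi\big(x^\alpha(1-x)^\beta\big)=\big(x^\alpha(1-x)^\beta\big)^p\left(\frac{1-x^p}{(1-x)^p}\right)^{\beta},$$
where the last factor is a binomial series. It maps the $\lambda$-eigenspace to the $p\lambda$-eigenspace. After enlarging $W$, take for $o$ a point above a root of unity $\neq1$ of order prime to $p$.

Let $\lambda_1,\lambda_2\in\Lambda$ be a $p$-admissible pair, and put $\omega_i=\omega_{\lambda_i}$. As $p\lambda_i\in\Phi$, the $p\lambda_i$-eigenspace of $H^1_{\rm dR}(U)$ is spanned by $\omega_{p\lambda_i}$. So
\begin{equation}\label{eigen}
\frac{\phi^*}{p}\omega_i=\omega_i'+dg_i,\qquad\omega_i'=c_i\,\omega_{p\lambda_i},
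\end{equation}
with $c_i\in K$ and $g_i$ in the $p\lambda_i$-eigenspace of $A[1/p]$. The projectors onto eigenspaces are $p$-integral, so assertion 1) of Theorem \ref{criterion} gives $c_i\in W$ and $g_i\in A$.

Suppose $\kappa(C_\Lambda)$ is torsion. The form $T$ has character $p(\lambda_1+\lambda_2)$. This character is not in $\Phi$, so it does not occur in $V$. Assertion 2) of Theorem \ref{criterion} then gives $T\in dA$.

We expand at the cusp above $x=0$ where the functions $(1-x)^\beta$ take the value $1$. A parameter there is $z=x^{1/e}$, where $e$ is the ramification index. Put
$$k_i=\lfloor p\alpha_i\rfloor,\qquad m_i=e(p\alpha_i-k_i).$$
We have $e\alpha_i\in\Z$, $p\nmid e$, $1\leq k_i\leq p-1$ and $k_1+k_2=p$. Hence
$$0<m_i<pe\alpha_i,\qquad p\nmid m_i,\qquad p\mid m_1+m_2.$$
In the differential of a series with coefficients in $W$, the coefficient of $z^{m}dz/z$ is divisible by $p$ whenever $m$ is. The form $\phi^*\omega_i/p$ starts with $e\,z^{pe\alpha_i}dz/z$, so (\ref{eigen}) shows that $c_i$ is a unit. Also $g_i$ has no constant term, since the stabilizer of the cusp acts on it by a non-trivial character. Thus there are units $u_i\in W^\times$ with
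$$\omega_i'=(u_iz^{m_i}+\cdots)\frac{dz}{z},\qquad g_i=-\frac{u_i}{m_i}z^{m_i}+\cdots.$$
Substituting in the definition of $T$, we find
$$T=\left(\frac{u_1u_2}{m_2}\,z^{m_1+m_2}+\cdots\right)\frac{dz}{z}.$$
The leading coefficient is a unit and $p\mid m_1+m_2$. This contradicts $T\in dA$. \qed

\medskip

For Theorem \ref{finite} we need a supply of admissible pairs.

\begin{lemma}\label{supply}
Let $\bS\subset\T$ be an infinite closed subgroup that lies in no exceptional subgroup. After a permutation of the coordinates, $\bS$ contains a $p$-admissible pair for infinitely many primes $p$.
\end{lemma}

{\it Proof}. Assume first that no coordinate vanishes identically on the identity component of $\bS$. After a permutation, $\bS$ contains the circle $\theta\mapsto\theta(-1,u,v)$, for some positive rational numbers $u,v$ with $u+v=1$. If $\bS=\T$ we take $u=1/3$.

We claim that $\bS$ contains a point $(0,\beta,-\beta)$, with $0<\beta<1$, such that $p\beta-u\notin\Z$ for infinitely many primes $p$. If $u\neq1/2$, take $\beta=u$ and $p\equiv-1$ modulo the denominator of $u$. If $u=1/2$, the circle is the identity component and is exceptional, so $\bS$ has another component. That component contains a point $(0,\beta,-\beta)$ with $\beta\in\Q$ and $2\beta\notin\Z$. We then take $p\equiv1$ modulo the denominator of $\beta$. This proves the claim.

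Fix a large $p$ as in the claim, and let $\beta'\in(0,1)$ be the fractional part of $p\beta-u$. For small $\varepsilon>0$ put
$$\lambda_1=\frac{2\varepsilon}{p}(-1,u,v),\qquad
\lambda_2=(0,\beta,-\beta)-\frac{1+\varepsilon}{p}(-1,u,v).$$
Both points lie in $\bS\cap\Phi$, and $\lfloor p\alpha_1\rfloor=p-1$, $\lfloor p\alpha_2\rfloor=1$. The three points
\begin{align*}
p\lambda_1&=(1-2\varepsilon,\ 2\varepsilon u,\ 2\varepsilon v),\\
p\lambda_2&=(\varepsilon,\ \beta'-\varepsilon u,\ 1-\beta'-\varepsilon v),\\
-p(\lambda_1+\lambda_2)&=(\varepsilon,\ 1-\beta'-\varepsilon u,\ \beta'-\varepsilon v)
\end{align*}
also lie in $\Phi$. So the pair is $p$-admissible.

In the remaining case we may assume $\bS=\{n\beta=0\}$ with $n\geq3$. Let $p\equiv1$ mod $n$ with $p\geq7$, and put $\theta=(n-1)/2n$. Take $\lambda_1,\lambda_2$ with second coordinate $1/n$ and with
$$p\alpha_1=\frac{p-1}{2}+\theta,\qquad p\alpha_2=\frac{p+1}{2}+\theta.$$
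Then $\alpha_i<\frac12+\frac1p<1-\frac1n$, so $\lambda_i\in\Phi$. Moreover $p\lambda_i=(\theta,\frac1n,\theta)$ and $-p(\lambda_1+\lambda_2)=(\frac1n,1-\frac2n,\frac1n)$ lie in $\Phi$. Again the pair is $p$-admissible. \qed

\medskip

{\it Proof of Theorem \ref{finite}}. Suppose there are infinitely many such groups $\Lambda_j$. Their orders tend to infinity, hence so do the orders of their largest Sylow subgroups. Replace $\Lambda_j$ by the product of at most seven of its Sylow subgroups: the largest one and, for each exceptional subgroup, one that it does not contain. The new groups still lie in no exceptional subgroup, their Ceresa classes are still torsion, and their orders still tend to infinity. Each of these orders now has at most seven prime divisors.

Closed subgroups of $\T$ satisfy the descending chain condition. Choose one, $\bS$, that is minimal among those containing $\Lambda_j$ for infinitely many $j$, and discard the other indices. By minimality, each non-trivial character of $\bS$ is non-trivial on $\Lambda_j$ for large $j$. By Weyl's criterion the $\Lambda_j$ become equidistributed in $\bS$. In particular, each non-empty open subset of $\bS$ meets $\Lambda_j$ for large $j$.

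The group $\bS$ satisfies the hypotheses of Lemma \ref{supply}. Permute the coordinates accordingly, and choose eight primes $p$ for which $\bS$ contains a $p$-admissible pair. Admissibility is an open condition, so for large $j$ the group $\Lambda_j$ contains an admissible pair for each of the eight primes. One of these primes does not divide $|\Lambda_j|$. Also $|\Lambda_j\cap\Phi|\geq3$ for large $j$, because $\bS\cap\Phi$ is infinite and open in $\bS$. This contradicts Theorem \ref{admissible}. \qed

\medskip

We turn to prime degree, and return to the notation of Section \ref{soule}. The following computation is where the distinctness of $a,b,c$ enters. We write $e_{ij}$ for the elementary $3\times3$ matrices.

\begin{lemma}\label{bracket}
Let $(a,b,c)$ and $(t_1,t_2,t_3)$ each be a triple of distinct non-zero elements of $\F_\ell$ with sum $0$. Put $t=t_1+t_2$ and $\Theta={\rm diag}(t,t_2,0)$. Then the Lie polynomial $[D_3,D_5](Y)$ does not vanish at
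$$X=a\Theta,\qquad Y=b\Theta+e_{12}+e_{23}.$$
\end{lemma}

{\it Proof}. Fix $X=a\Theta$ and let $Y=b\Theta+y_1e_{12}+y_2e_{23}+y_3e_{13}$ vary in affine $3$-space. The derivation $D_m$ defines the vector field $v_m$ with $v_m(Y)=D_mY$. Likewise $[D_3,D_5]$ defines $[v_3,v_5]$. It suffices to show that $[v_3,v_5]$ sends the function $s=y_3/(y_1y_2)$ to a non-zero constant.

We have
\begin{align*}
D_3Y&=(\y\x\x+\y\y\x)Y,\\
D_5Y&=(2\y\x\x\x\x+2\y\y\y\y\x+3\y\y\x\x\x+3\y\x\y\y\x+\y\x\x\y\x+\y\y\y\x\x)Y.
\end{align*}
Each word ends in $\x$, so the final $Y$ may be replaced by its strictly upper triangular part. On such matrices, in the basis $e_{12},e_{23},e_{13}$,
\begin{align*}
\x(w_1,w_2,w_3)&=(at_1w_1,\ at_2w_2,\ atw_3),\\
\y(w_1,w_2,w_3)&=(bt_1w_1,\ bt_2w_2,\ btw_3+y_1w_2-y_2w_1).
\end{align*}
Consider a word of length $m$ with $i$ letters $\y$, and let $J$ be the set of their positions, counted from the left. By these formulas its contribution to $v_m(s)$ is
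$$a^{m-i}b^i(t^m-t_1^m-t_2^m)\,s+a^{m-i}b^{i-1}\sum_{j\in J}t^{j-1}(t_2^{m-j}-t_1^{m-j}).$$
Put $r=t_1t_2$ and $\delta=t_2-t_1$. Summing over the words gives $v_m(s)=A_ms+B_m$, where
\begin{align*}
A_3&=3ab(a+b)\,rt,\\
B_3&=a(a+2b)\,\delta t,\\
A_5&=10ab(a+b)(a^2+ab+b^2)\,rt(t^2-r),\\
B_5&=a\delta t\,\big[(2a^3+8a^2b+12ab^2+8b^3)t^2-(4a^3+11a^2b+9ab^2+6b^3)r\big].
\end{align*}
So $[v_3,v_5](s)=A_5B_3-A_3B_5$, which factors as
$$a^2b(a+b)(a-b)(2a+b)(a+2b)\cdot rt^2\,\delta\,(2t_1+t_2)(t_1+2t_2).$$
Up to sign, each factor is an entry of one of the two triples, a product of such entries, or a difference of two entries of the same triple. So the product is non-zero. \qed

\begin{lemma}\label{triple}
Let $\ell,a,b,c$ be as in Theorem \ref{prime}, and put $\lambda=(a,b,c)/\ell$. There are distinct $t_1,t_2,t_3\in\F_\ell^\times$ with sum $0$ such that $t_i\lambda\in\Phi$ for $i=1,2,3$.
\end{lemma}

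{\it Proof}. The set of $t$ with $t\lambda\in\Phi$ has $k=(\ell-1)/2$ elements. By Dias da Silva and Hamidoune \cite{DH}, the sums of three distinct elements of a $k$-element subset of $\F_\ell$ take at least $\min(\ell,3k-8)$ values. For $\ell\geq19$ they therefore take the value $0$. Up to scaling and permuting $(a,b,c)$, six cases remain:
$$\begin{array}{c|cccccc}
\ell&7&11&13&13&17&17\\ \hline
(a,b,c)&(1,2,4)&(1,2,8)&(1,2,10)&(1,3,9)&(1,2,14)&(1,3,13)\\
(t_1,t_2,t_3)&(1,2,4)&(1,3,7)&(1,4,8)&(1,3,9)&(1,5,11)&(1,4,12)
\end{array}$$
In each of them the last row gives a solution. \qed

\medskip

{\it Proof of Theorem \ref{prime}}. Let $C$ be the curve, $o$ its cusp above $x=0$, and $K=\Q(\mu_\ell)$. We use Section 3 with $p=\ell$. Let $F_1\subset F$ be the kernel of the homomorphism $F\ra\F_\ell$ given by $\xi_0\mapsto a$, $\xi_1\mapsto b$. The group $\Pi$, with its Galois action, is the quotient of $F_1$ by the closed normal subgroup generated by $\xi_0^\ell,\xi_1^\ell,\xi_\infty^\ell$. Conjugation by $\xi_0$ gives the action on $\Pi$ of a generator of the covering group. This action commutes with $G_K$.

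Let $\zeta$ be a primitive $\ell$-th root of unity, and put $L=\Q_\ell(\zeta)$ and $\varpi=\zeta-1$. For $j\in\F_\ell^\times$, let $H_j\subset H\otimes L$ and $E_j\subset E\otimes L$ be the subspaces on which composition with this conjugation is multiplication by $\zeta^{aj}$. The $H_j$ are lines and they span $H\otimes L$, so $G_K$ acts on $H$ through an abelian quotient. Choose $t_1,t_2,t_3$ by Lemma \ref{triple}, and put $t=t_1+t_2$. As $t\neq0$, the line $H_{t_1}\otimes H_{t_2}$ lies in $R\otimes L$. Its preimage $E'$ in $E_t$ is an extension of $G_K$-modules
\begin{equation}\label{small}
0\ra H_t\ra E'\ra H_{t_1}\otimes H_{t_2}\ra0.
\end{equation}

{\it Step 1: the sequence (\ref{small}) does not split.} With $\Theta$ as in Lemma \ref{bracket}, define an upper triangular representation $\rho$ of $F$ over $\Z_\ell[\zeta]$ by
$$\rho(\xi_0)=\zeta^{a\Theta},\qquad\rho(\xi_1)=\zeta^{b\Theta}+\varpi(e_{12}+e_{23}).$$
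It is well defined, because these matrices are congruent to $1$ modulo $\varpi$. Modulo $\varpi^2$ they are $1+\varpi X$ and $1+\varpi Y$, for the matrices $X,Y$ of Lemma \ref{bracket}. Hence, if $f\in F^m$ has class $\psi$, then
$$\rho(f)\equiv1+\varpi^m\psi(X,Y)\mod\varpi^{m+1}.$$
By Lemmas \ref{commutator} and \ref{bracket}, the commutator $\tau\in G_K$ satisfies $\rho(\xi_1^{-1}\tau(\xi_1))\neq1$. So $\rho\circ\tau\neq\rho$.

Each of $\rho(\xi_0),\rho(\xi_1),\rho(\xi_\infty)$ has three distinct eigenvalues in $\mu_\ell$, and so has order $\ell$. Thus $\rho|_{F_1}$ is a unipotent representation that factors through $\Pi$. Its entries give elements
$$\rho_{12}\in H_{t_1},\qquad\rho_{23}\in H_{t_2},\qquad\rho_{13}\in E_t.$$
Since $\rho_{13}$ maps to $\rho_{12}\otimes\rho_{23}$, it lies in $E'$. If (\ref{small}) were split, $G_K$ would act on $E'$ through an abelian quotient, and $\tau$ would fix all three entries. Then $\rho\circ\tau$ and $\rho$ would agree on $F_1$. They also agree on $\xi_0$, which together with $F_1$ generates $F$. This is a contradiction.

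{\it Step 2: if $\kappa(C)$ is torsion, then (\ref{small}) splits.} The class of (\ref{small}) is the image of $[E]$ under the projection of $\Hom(R,H)\otimes L$ onto the line
$$Q=\Hom_L(H_{t_1}\otimes H_{t_2},H_t).$$
Let $M$ be as in Lemma \ref{level}. It is enough to show that $M\otimes L$ maps to zero in $Q$. Otherwise $Q$, viewed over $\Q_\ell$, is a quotient of a rational Tate module over a finite extension of $K$. At a place above $\ell$, the Hodge--Tate decomposition of $Q\otimes_{\Q_\ell}\C_\ell$ then involves only $\C_\ell$ and $\C_\ell(1)$.

On the other hand, this space is the sum of the lines $Q\otimes_{L,\iota}\C_\ell$ over all embeddings $\iota:L\ra\C_\ell$. As $\iota$ varies, the characters of the covering group on the three lines $H_{t_i}\otimes_{L,\iota}\C_\ell$ run through all the triples $(kt_1\lambda,kt_2\lambda,kt_3\lambda)$ with $k\in\F_\ell^\times$. The Hodge--Tate decomposition
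$$H\otimes\C_\ell=\big(H^0(C,\Omega^1)\otimes\C_\ell(-1)\big)\oplus\big(H^1(C,{\mathcal O})\otimes\C_\ell\big)$$
respects the covering group. Take the embedding for which $k=1$. Then $H_{t_1}$ and $H_{t_2}$ fall in the first summand, and $H_t=H_{-t_3}$ falls in the second. So $Q\otimes_{L,\iota}\C_\ell\simeq\C_\ell(2)$, a contradiction.

Steps 1 and 2 together show that $\kappa(C)$ has infinite order. \qed

\end{document}
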